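\documentclass[reqno,11pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.25in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks[4]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\vp}{\varphi}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}

\title[Whitham's highest waves of every period]{Convexity and uniqueness of Whitham's highest waves of every period}
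\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for each period the Whitham equation has exactly one even
traveling wave of greatest height that is monotone from crest to trough,
and that this wave is strictly convex between its cusps. The same holds for
the highest solitary wave. We also find the second term of the profile at
the cusp and prove that its coefficient is always positive. This establishes
the conjecture of Ehrnstr\"om and Wahl\'en for all periods. The period
$2\pi$ had been treated by Enciso, G\'omez-Serrano and Vergara with the aid
of a computer, which our proof does not need.
\end{abstract}

\maketitle

\section{Introduction}

The Whitham equation~\cite{Whitham},
\[
\partial_t v+\partial_x(Lv+v^2)=0\,,\qquad
\widehat{Lf}(\xi):=m(\xi)\widehat f(\xi)\,,\qquad
m(\xi):=\Big(\frac{\tanh\xi}{\xi}\Big)^{1/2},
\]
couples the nonlinearity of the KdV equation with the exact phase speed of
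linear gravity waves on water of unit depth. Its traveling waves
$v(x,t)=\vp(x-\mu t)$ are governed by
\begin{equation}\label{Wphi}
L\vp-\mu\vp+\vp^2=0\,.
\end{equation}
Since $L$ has negative order, a solution can be singular where it reaches
the height $\mu/2$, and Whitham predicted that it would form a square root
cusp there~\cite[p.~479]{Whitham2}. The waves we study are the following.

\begin{defi}\label{D.wave}
Let $0<P\leq\infty$. A highest wave of period $P$ is a bounded, continuous,
nonconstant, even solution $\vp$ of~\eqref{Wphi} that is nonincreasing on
$[0,P/2)$ and satisfies $\vp(0)=\mu/2$. If $P<\infty$, we require that $\vp$
be $P$-periodic and $\mu\leq1$. If $P=\infty$ (the solitary case), we
require that $\vp$ tend to~$0$ at infinity.
\end{defi}

The speed $\mu$ is one of the unknowns. The conditions $\mu\leq 1$ and
$\vp(\infty)=0$ serve only to remove the Galilean symmetry
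$(\vp,\mu)\mapsto(\vp+1-\mu,2-\mu)$.

Ehrnstr\"om and Wahl\'en~\cite{EW} obtained highest waves of every finite
period by global bifurcation and proved that their optimal H\"older
regularity is $C^{1/2}$. Highest solitary waves were later found by Truong,
Wahl\'en and Wheeler~\cite{TWW} and by Ehrnstr\"om, Nik and
Walker~\cite{ENW}. These constructions leave the shape of the wave largely
undetermined, and the following was proposed in~\cite{EW}.

\begin{conjecture}[Ehrnstr\"om and Wahl\'en]\label{conj}
The highest wave is convex between consecutive crests, and
$\vp(x)=\frac\mu2-\sqrt{\pi/8}\,|x|^{1/2}+o(|x|)$ as $x\to0$.
\end{conjecture}

For $P=2\pi$, Enciso, G\'omez-Serrano and Vergara~\cite{EGV} gave a
computer-assisted construction of a convex highest wave that has this
expansion, with an error $O(|x|^{1+\eta})$ for some unspecified $\eta>0$. A
computer-assisted approach to uniqueness, which as far as we know concerns
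the same period, was announced in~\cite{GS}, and we claim no priority for
uniqueness when $P=2\pi$. The method of~\cite{EGV} has since produced cusped
waves of related equations~\cite{DGS,Dahne}.

For other periods and for solitary waves, the results we are aware of are
local. Ehrnstr\"om, M{\ae}hlen and Varholm~\cite{EMV} proved the expansion
with an error $o(|x|^{1/2})$. Lien~\cite{Lien} recently found the leading
behavior of all the derivatives of $\vp$ at the cusp, which yields convexity
on each side of the crest in a small neighborhood.

In this paper we prove Conjecture~\ref{conj} for all periods and for
solitary waves, together with uniqueness and the exact order of the error.

\begin{theorem}\label{mainthm}
For each $P\in(0,\infty]$ there is exactly one highest wave $\vp$ of
period~$P$. It belongs to $C^{1/2}(\RR)$, is smooth on $(0,P)$ and strictly
decreasing on $[0,P/2)$, and
\[
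\vp''(x)>0\qquad\text{for all } 0<x<P\,.
\]
Moreover, there is a constant $c_P>0$ such that
\begin{equation}\label{asymp}
\vp(x)=\frac\mu2-\sqrt{\frac\pi8}\,|x|^{1/2}+c_P|x|^{\frac12+p_0}
+O\big(|x|^{\frac12+2p_0}\big)
\end{equation}
as $x\to0$, where $p_0$ is the only solution in $(\frac12,\frac34)$ of
\begin{equation}\label{p0}
\big(1+\tan\tfrac{\pi p}2\big)\,\Gamma(p+\tfrac32)=\sqrt\pi\,\Gamma(p+2)\,.
\end{equation}
\end{theorem}

By uniqueness, the theorem applies to the very waves constructed
in~\cite{EW,TWW,ENW}. The number $p_0=0.611\ldots$ is one of the exponents
used in~\cite{EGV} to design an approximate solution. Formula~\eqref{asymp}
shows that it occurs in the true wave, so the best value of $\eta$
in~\cite{EGV} is $p_0-\frac12$.

Let us describe the proof. As in~\cite{EW,EGV}, we work with
$u:=\frac\mu2-\vp$, which solves
\begin{equation}\label{reduced}
u^2=\cL u\,,\qquad \cL u(x):=Lu(x)-Lu(0)\,.
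\end{equation}
There are three obstacles to overcome.

The first is that one cannot rely on the map $u\mapsto\sqrt{\cL u}$ to
preserve concavity. We therefore compose it with the operation of taking the
concave envelope. A fixed point of the new map could fail to
solve~\eqref{reduced} only on intervals where it is affine, and the quotient
$\cL u/u^2$ would have a local minimum inside any such interval. Our central
estimate, Proposition~\ref{P.key}, shows that this cannot happen for any
concave~$u$. The same estimate makes the concavity of the solution strict.
It is proved by comparing three moments of the measure $-u''$, and it only
requires rough bounds for the kernel of $L$, which are uniform in the period.

The second is that the kernel of $\cL$ changes sign, so there is no obvious
comparison principle from which to deduce uniqueness. However, the
derivative of any monotone solution $\tilde u$ is a ground state of the
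operator $2\tilde u-L$ on odd functions. Testing this operator on the
derivative of the concave solution $u$ gives
$\int(u-\tilde u)^2|u''|\leq0$.

The third is that the operator appearing in the linearization has norm
$0.997\ldots$ in the weighted space of~\cite{EGV}, which leaves almost no
room for a Neumann series. We instead invert the linearization at the crest
with the Mellin transform. This expresses $c_P$ as the integral of a
function of one sign.

These results have counterparts for the Stokes wave of extreme form, whose
crest is a corner~\cite{AFT}. Plotnikov and Toland~\cite{PT} proved that a
convex extreme Stokes wave exists by complex-analytic methods, which play no
role here. Our analysis at the crest is in the spirit of the work of Amick
and Fraenkel~\cite{AF} and McLeod~\cite{McLeod}, where the exponents are also
roots of a transcendental equation.

We use three published results about the Whitham equation. The first is
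formula~\eqref{Knu} below for the kernel of $L$, from~\cite[Section 2]{EW}.
The other two are:
\begin{itemize}
\item[(A)] A bounded continuous solution $\vp\leq\mu/2$ of~\eqref{Wphi} is
smooth on any open set where $\vp<\mu/2$ \cite[Theorem 5.1]{EW}.
\item[(B)] If $u\geq0$ is a bounded, continuous, even solution
of~\eqref{reduced} that is $C^1$ and increasing for small $x>0$, then
$u(x)/\sqrt x\to\sqrt{\pi/8}$ as $x\to0^+$ \cite[Main Theorem]{EMV}.
\end{itemize}
Fact (B) is needed only for~\eqref{asymp}.

Section~\ref{S.kernel} collects the bounds for the kernel, and
Section~\ref{S.reduced} contains the central estimate. In
Section~\ref{S.convexity} we construct concave approximate solutions and
pass to the limit. Uniqueness is the subject of Section~\ref{S.unique}. In
Section~\ref{S.linear} we derive~\eqref{asymp} and complete the proof of
Theorem~\ref{mainthm}. The Mellin transform computations are deferred to
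Appendix~\ref{S.appendix}.

\section{Some lemmas about the Whitham kernel}\label{S.kernel}

Throughout the paper,
\[
\ka:=\frac1{\sqrt{2\pi}}\,,\qquad \la:=\frac{\pi\ka}2=\sqrt{\frac\pi8}\,,
\qquad \ell:=\frac P2\,.
\]
When $\ell=\infty$, an interval with right endpoint $\ell$ is understood to
be open there.

One has $Lf=K*f$, where $\int_\RR K=1$ and, by~\cite{EW},
\begin{equation}\label{Knu}
K(x)=\int e^{-s|x|}\,d\nu(s)\,,\qquad
d\nu(s):=\frac1\pi\sum_{n=1}^\infty
\mathbf 1_{(s_n,n\pi)}(s)\Big(\frac{|\tan s|}{s}\Big)^{1/2}ds\,,
\end{equation}
with $s_n:=(n-\frac12)\pi$. In particular, $\nu$ is supported in
$[\frac\pi2,\infty)$.

\begin{lemma}\label{L.K}
The function $R(x):=K(x)-\ka|x|^{-1/2}$ is smooth and even on $\RR$, with
\[
R\leq0\,,\qquad |R''|\leq\tfrac3{16}\ka\,,\qquad |R^{(4)}|\leq\tfrac12\ka\,.
\]
Furthermore, $|K'(x)|\leq\ka x^{-3/2}$ for $x>0$, and $xK(x)\leq\ka/4$ for
$x\geq1$.
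\end{lemma}

\begin{proof}
The Fourier transform of $\ka|x|^{-1/2}$ is $|\xi|^{-1/2}$, so
\[
R(x)=-\frac1\pi\int_0^\infty\big(1-\sqrt{\tanh\xi}\,\big)\,\xi^{-1/2}\cos(x\xi)\,d\xi\,.
\]
The functions $1-\sqrt{\tanh\xi}$ and $\xi^{-1/2}$ are positive, decreasing
and convex, hence so is their product. The cosine transform of such a
function is nonnegative (P\'olya's criterion), so $R\leq0$. Since
$\tanh\xi\geq(1-e^{-2\xi})^2$, we have $1-\sqrt{\tanh\xi}\leq e^{-2\xi}$, and
therefore
\[
|R''|\leq\frac{\Gamma(5/2)}{2^{5/2}\pi}=\frac{3\ka}{16}\,,\qquad
|R^{(4)}|\leq\frac{\Gamma(9/2)}{2^{9/2}\pi}=\frac{105\ka}{256}\,.
\]
Next, $se^{-2sx/3}\leq 3/(2ex)$, so~\eqref{Knu} and $R\leq0$ give
\[
|K'(x)|\leq\frac3{2ex}K(x/3)\leq\frac{3\sqrt3}{2e}\,\ka x^{-3/2}\leq\ka x^{-3/2}\,.
\]
Finally, $|\tan s|=\cot(s-s_n)\leq(s-s_n)^{-1}$ on $(s_n,n\pi)$. Thus
\[
K(1)\leq\frac1\pi\sqrt{\frac2\pi}\,\sum_{n=1}^\infty e^{-s_n}\int_0^\infty
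\frac{e^{-t}}{\sqrt t}\,dt=\frac{\ka}{\sqrt\pi\,\sinh(\pi/2)}<\frac\ka4\,,
\]
because $\sqrt\pi>1.77$ and $\sinh(\pi/2)>2.3$. The function $xK(x)$
decreases on $[1,\infty)$, as $xe^{-sx}$ does for each $s\geq\pi/2$.
\end{proof}

For $P<\infty$, the periodized kernel is $K_P(x):=\sum_{n\in\Z}K(x+nP)$.
Summing the geometric series in~\eqref{Knu}, we get
\begin{align}
K_P(x)&=\int e_s(x)\,d\nu(s)\,,\quad
e_s(x):=\frac{\cosh(s(\ell-x))}{\sinh(s\ell)}\,, && 0<x<P\,,\label{KP}\\
N(x)&:=K_P(x)-K(x)=\int\frac{2\cosh(sx)}{e^{sP}-1}\,d\nu(s)\,, && |x|<P\,.\label{N}
\end{align}
For $P=\infty$ we put $K_P:=K$, $e_s(x):=e^{-sx}$, $N:=0$ and
$K_P(\ell):=0$. In both cases we set
\[
k(x):=K_P(x)-K_P(\ell)\,,\qquad k_1(x):=\int_0^xk\,,\qquad
k_2(x):=\int_0^xk_1\,.
\]
The function $k$ is even, nonnegative, strictly convex on $(0,P)$ and
strictly decreasing on $(0,\ell]$. As $N$ is nondecreasing on $[0,\ell]$ and
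$e_s''=s^2e_s\geq2e_s$ on the support of $\nu$,
\begin{equation}\label{kbasic}
k(x)\leq K(x)\leq\ka x^{-1/2}\,,\qquad k''(x)\geq2k(x)\,,\qquad 0<x<\ell\,.
\end{equation}
Two positive functions on $(0,\ell)$ will enter the central estimate:
\[
J(x):=k_1(x)-xk(x)=-\int_0^xt\,k'(t)\,dt\,,\qquad
\sigma(x):=xk''(x)-k'(x)\,.
\]
Observe that $J$ is increasing.

\begin{lemma}\label{L.k}
If $0<t<x\leq\min\{1,\ell/2\}$, then
\[
k(t)-k(x)\leq\ka\big(t^{-1/2}-\tfrac56x^{-1/2}\big)\,,\qquad
J(x)\geq\tfrac78\ka x^{1/2}\,,\qquad
\sigma(x)\geq\tfrac{13}{12}\ka x^{-3/2}\,.
\]
\end{lemma}

\begin{proof}
On $(0,P)$ we have $k(t)=\ka t^{-1/2}+R(t)+N(t)$ up to a constant, and
$R'$, $N'$, $R'''$ vanish at~$0$. The first bound holds because
$N(t)\leq N(x)$ and
$R(t)-R(x)\leq\frac3{32}\ka x^2\leq\frac16\ka x^{-1/2}$.

If $P<\infty$, then $N'$ is convex on $[0,P)$ by~\eqref{N}, and
$N'(\ell)=|K'(\ell)|$ since $K_P'(\ell)=0$. Using Lemma~\ref{L.K},
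$\ell\geq2x$ and $2^{-5/2}<\frac3{16}$, we obtain
\[
N'(t)\leq\frac t\ell\,|K'(\ell)|\leq\ka t\ell^{-5/2}\leq\tfrac3{16}\ka tx^{-5/2}\,.
\]
The resulting bound is trivial if $P=\infty$, and it also holds for $R'(t)$
because $x\leq1$. Hence
$J(x)=\ka x^{1/2}-\int_0^xt\,(R'+N')\,dt\geq\ka x^{1/2}-\frac18\ka x^{1/2}$.

Lastly, $N'''(t)\geq0$ and $|R'''(t)|\leq\ka t/2$, so
\[
\sigma(x)=\tfrac54\ka x^{-3/2}+\int_0^xt\,(R'''+N''')\,dt
\geq\tfrac54\ka x^{-3/2}-\tfrac16\ka x^3\geq\tfrac{13}{12}\ka x^{-3/2}\,.\qedhere
\]
\end{proof}

\section{The reduced equation}\label{S.reduced}

By a \emph{profile} we mean a bounded, continuous, even function
$u\not\equiv0$ on $\RR$ that vanishes at~$0$, is nondecreasing on
$[0,\ell]$, and is $P$-periodic if $P<\infty$. We identify a profile with
its restriction to $[0,\ell]$, and call it concave if this restriction is.
The following reduction is taken from~\cite{EW,EGV}.

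\begin{prop}\label{P.reduction}
The formula $u=\frac\mu2-\vp$ gives a bijection between the highest waves of
period~$P$ and the profiles that solve~\eqref{reduced}.
\end{prop}

\begin{proof}
Since $L1=1$, equation~\eqref{Wphi} reads $u^2=Lu-\frac14\mu(2-\mu)$. When
$u(0)=0$, this is equivalent to~\eqref{reduced} together with
\begin{equation}\label{mu}
\mu(2-\mu)=4Lu(0)\,.
\end{equation}
It remains to see that a profile solving~\eqref{reduced} determines exactly
one admissible $\mu$. If $P<\infty$, averaging~\eqref{reduced} shows that
$Lu(0)$ is the mean of $u-u^2$. Thus $0<Lu(0)<\frac14$, and~\eqref{mu} has
exactly one root $\mu\leq1$. If $P=\infty$, the decay of $\vp$ means that
$\mu=2u(\infty)$. This value satisfies~\eqref{mu}, as one sees by letting
$x\to\infty$ in~\eqref{reduced}.
\end{proof}

On odd functions of period $P$, the operator $L$ acts through the symmetric
kernel
\[
G(x,y):=k(x-y)-k(x+y)\,,\qquad 0<x,y<\ell\,.
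\]
As observed in~\cite{EW}, $G$ is positive. Indeed,
$|x-y|<\min\{x+y,P-x-y\}$.

\begin{lemma}\label{L.G}
For any profile $u$ and $x\in[0,\ell]$,
\[
\cL u(x)=\int_0^x\int_0^\ell G(t,y)\,du(y)\,dt\,.
\]
In particular, $\cL u$ is absolutely continuous and strictly increasing on
$[0,\ell]$.
\end{lemma}

\begin{proof}
The function $M(x,y):=\int_0^xG(t,y)\,dt=k_1(x-y)-k_1(x+y)+2k_1(y)$ vanishes
at $y=0$ and as $y\to\ell$. By parity and periodicity,
\[
\cL u(x)=\int_0^\ell\big(k(x-y)+k(x+y)-2k(y)\big)u(y)\,dy
=-\int_0^\ell\partial_yM(x,y)\,u(y)\,dy\,.
\]
Now integrate by parts and apply Tonelli's theorem.
\end{proof}

To a concave profile $u$ we associate the positive measure $z$ on $(0,\ell]$
defined by $z((x,\ell])=u'(x^+)$ for $0<x<\ell$. Thus $z=-u''$ on $(0,\ell)$,
and
\begin{equation}\label{uz}
u(x)=\int\min\{x,a\}\,dz(a)\,.
\end{equation}
The action of $\cL$ on the functions $\min\{\cdot,a\}$ is described by
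\begin{align*}
A(x,a)&:=\int_0^aM(x,y)\,dy=2k_2(x)+2k_2(a)-k_2(x-a)-k_2(x+a)\,,\\
B(x,a)&:=\partial_xA(x,a)=2k_1(x)-k_1(x-a)-k_1(x+a)\,,\\
D(x,a)&:=-\partial_x^2A(x,a)=k(x-a)+k(x+a)-2k(x)\,.
\end{align*}
Since $k_2$ is even and convex on $\RR$, it follows from~\eqref{kbasic} that
\begin{equation}\label{Abound}
0\leq A(x,a)\leq2k_2(\min\{x,a\})\leq\tfrac83\ka\min\{x,a\}^{3/2}\,.
\end{equation}

\begin{lemma}\label{L.F}
Let $u$ be a concave profile and $F:=\cL u$. Then $F\in C^1(0,\ell)$, and
\[
F(x)=\int A(x,a)\,dz(a)\leq\tfrac83\ka\sqrt x\,u(x)\,,\qquad
F'(x)=\int B(x,a)\,dz(a)\,.
\]
Moreover, $F'$ is locally absolutely continuous and
$F''(x)=-\int D(x,a)\,dz(a)$ almost everywhere. On an open interval where
$u$ is affine, $F$ is $C^2$ and this formula holds at every point.
\end{lemma}

\begin{proof}
The formula for $F$ follows from Lemma~\ref{L.G} and Tonelli's theorem, and
the bound from~\eqref{uz} and~\eqref{Abound}. Let $x$ range over a compact
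interval $E\subset(0,\ell)$. For small $a$, both $B$ and $D$ are second
differences, with step $a$, of functions that are smooth near $E$. Hence
\[
\sup_{x\in E}|B(x,a)|+\int_E|D(x,a)|\,dx\leq C_E\min\{1,a^2\}\,,
\]
and the right side is $z$-integrable by~\eqref{uz}. If $E$ does not meet the
support of $z$, then $\sup_{x\in E}|D(x,a)|$ obeys the same bound on that
support. The remaining claims follow from Fubini's theorem and dominated
convergence.
\end{proof}

\begin{lemma}\label{L.ABD}
Let $x\in(0,\ell)$ and $a\in(0,\ell]$. If $a<x$, then
\begin{equation}\label{below}
D\geq k''(x)a^2\,,\qquad B+xD\geq\sigma(x)a^2\,,\qquad
A\leq2\int_0^a(a-t)\big(k(t)-k(x)\big)\,dt\,.
\end{equation}
If $a>x$, then
\begin{equation}\label{above}
D\geq-2k(x)\,,\qquad B+xD\geq2J(x)\,,\qquad A\leq x^2k(x)+2xJ(x)\,.
\end{equation}
If $a>x\geq\ell/2$, then $D\geq0$.
\end{lemma}

\begin{proof}
Let $a<x$. Then $[x-a,x+a]\subset(0,P)$, and~\eqref{KP} gives
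\[
D=\int2(\cosh sa-1)\,e_s(x)\,d\nu(s)\,,\qquad
B=-\int\frac{2(\cosh sa-1)}{s^2}\,e_s'(x)\,d\nu(s)\,.
\]
As $2(\cosh sa-1)\geq s^2a^2$ and $e_s'(x)<0$, we get $D\geq a^2k''(x)$ and
$B\geq-a^2k'(x)$. By the convexity of $k$,
\[
A=2k_2(a)-\int_{-a}^a(a-|t|)\,k(x+t)\,dt\leq2k_2(a)-a^2k(x)\,,
\]
which is the last bound in~\eqref{below}.

Let $a>x$. The first bound in~\eqref{above} holds because $k\geq0$. Since
$k$ is convex on $[a-x,a+x]\subset(0,P)$,
\[
B=2k_1(x)-\int_{a-x}^{a+x}k\geq2k_1(x)-x\big(k(a-x)+k(a+x)\big)=2J(x)-xD\,.
\]
Also,
\[
A\leq2k_2(x)=x^2k(x)+2\int_0^x(x-t)\big(k(t)-k(x)\big)\,dt\leq x^2k(x)+2xJ(x)\,.
\]
Finally, if $P<\infty$, the function $a\mapsto k(a-x)+k(a+x)$ is convex on
$(x,P-x)$ and symmetric about $\ell$. Hence $D\geq2k(\ell-x)-2k(x)$, and
this is nonnegative for $x\geq\ell/2$.
\end{proof}

We come to the central estimate. It assumes that~\eqref{reduced} holds to
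first order at a single point.

\begin{prop}\label{P.key}
Let $u$ be a concave profile and $F:=\cL u$. Suppose that $u$ is
differentiable at a point $x\in(0,\ell)$, and that $F(x)=u(x)^2$ and
$F'(x)=2u(x)u'(x)$. Then
\[
Q(x):=2u'(x)^2+\int D(x,a)\,dz(a)>0\,.
\]
\end{prop}

\begin{proof}
The measure $z$ has no atom at $x$, and $Q(x)\in(-\infty,+\infty]$ is well
defined by Lemma~\ref{L.ABD}. Consider the moments
\[
w:=\int_{a>x}dz(a)\,,\qquad b:=\int_{a<x}a\,dz(a)\,,\qquad
q:=\int_{a<x}a^2\,dz(a)\,,
\]
so that $u'(x)=w$ and $u(x)=b+xw$. Assume for contradiction that
$\int D\,dz\leq-2w^2$. Since $z\neq0$ and $D>0$ for $a<x$, we must have
$w>0$. The last assertion of Lemma~\ref{L.ABD} then forces $x<\ell/2$.

Integrating the bounds for $D$ in Lemma~\ref{L.ABD}, we find
\begin{equation}\label{ineq1}
k''(x)\,q\leq2w\big(k(x)-w\big)\,.
\end{equation}
Furthermore, $\int(B+xD)\,dz\leq F'(x)-2xw^2=2wb$, so the bounds for $B+xD$
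give
\begin{equation}\label{ineq2}
\sigma(x)\,q\leq2w\big(b-J(x)\big)\,.
\end{equation}
In particular, $b\geq J(x)$. We will see that these inequalities are
incompatible with the remaining hypothesis, which is
\begin{equation}\label{ineq3}
(b+xw)^2=\int A(x,a)\,dz(a)\,.
\end{equation}

\smallskip\noindent\emph{Case 1: $x\leq1$.} For $a<x$, we
combine~\eqref{below}, Lemma~\ref{L.k} and the arithmetic-geometric mean
inequality $\frac83a^{3/2}\leq\frac{16}{27}x^{1/2}a+3x^{-1/2}a^2$ to get
\[
A\leq\ka\big(\tfrac83a^{3/2}-\tfrac56x^{-1/2}a^2\big)
\leq\ka\big(\tfrac{16}{27}x^{1/2}a+\tfrac{13}6x^{-1/2}a^2\big)\,.
\]
For $a>x$ we use~\eqref{Abound}. Write $w=\ka x^{-1/2}\bar w$,
$b=\ka x^{1/2}\bar b$ and $q=\ka x^{3/2}\bar q$. Then~\eqref{ineq3},
\eqref{ineq2} and Lemma~\ref{L.k} yield
\[
(\bar b+\bar w)^2\leq\tfrac83\bar w+\tfrac{16}{27}\bar b+\tfrac{13}6\bar q\,,
\qquad \tfrac{13}6\bar q\leq4\bar w\big(\bar b-\tfrac78\big)\,,\qquad
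\bar b\geq\tfrac78\,.
\]
Eliminating $\bar q$ and using $y^2\geq\frac56y-\frac{25}{144}$ with
$y=\bar b-\bar w$, we obtain
\[
\tfrac{16}{27}\bar b\geq(\bar b-\bar w)^2+\tfrac56\bar w
\geq\tfrac56\bar b-\tfrac{25}{144}\,.
\]
Thus $\bar b\leq\frac{75}{104}<\frac78$, a contradiction.

\smallskip\noindent\emph{Case 2: $x>1$.} Now $\ell/2>1$, so
$b\geq J(x)\geq J(1)\geq\frac78\ka$. By Lemma~\ref{L.K}, $xk(x)\leq\ka/4$.
From~\eqref{ineq1} and~\eqref{kbasic} we get $2k(x)q\leq k(x)^2/2$, whence
$q\leq\ka/16$. By~\eqref{Abound} and the Cauchy--Schwarz inequality,
\[
\int_{a<x}A\,dz\leq\tfrac83\ka\sqrt{bq}\leq\tfrac23\ka\sqrt{\ka b}\,.
\]
By~\eqref{above} and $J(x)\leq b$, we also have
$\int_{a>x}A\,dz\leq x^2k(x)w+2xbw$. So~\eqref{ineq3} implies
\[
b^2\leq x^2w\big(k(x)-w\big)+\tfrac23\ka\sqrt{\ka b}
\leq\tfrac1{64}\ka^2+\tfrac23\ka\sqrt{\ka b}\,.
\]
In other words, $y:=b/\ka\geq\frac78$ satisfies
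$(y^2-\frac1{64})/\sqrt y\leq\frac23$. But the left side is increasing in
$y$, and at $y=\frac78$ it equals $\frac34\sqrt{8/7}>\frac23$.
\end{proof}

\section{Approximate solutions and convexity}\label{S.convexity}

In this section we produce a strictly concave solution of~\eqref{reduced}
for each $P$. Proposition~\ref{P.key} enters the construction in the
following form, which does not depend on the size of $u$.

\begin{lemma}\label{L.nomin}
If a concave profile $u$ is affine on an open subinterval of $(0,\ell)$,
then $\rho:=\cL u/u^2$ has no local minimum in that interval.
\end{lemma}

\begin{proof}
Suppose that $x$ is a local minimum. Replacing $u$ by $\rho(x)u$, we may
assume that $\rho(x)=1$. Then the function $\cL u-u^2=(\rho-1)u^2$, which is
$C^2$ near $x$, has a local minimum at $x$ with value~$0$. So
Proposition~\ref{P.key} applies, and $Q(x)>0$. However, by Lemma~\ref{L.F},
$-Q(x)=(\cL u-u^2)''(x)\geq0$.
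\end{proof}

We first solve the equation outside a small neighborhood of the crest.

\begin{lemma}\label{L.approx}
Let $P<\infty$ and $0<\de\leq\ell/2$. There is a concave profile $u$ such
that $u^2=\cL u$ on $[\de,\ell]$ and
\begin{equation}\label{apriori}
u(x)\leq\min\big\{1,\tfrac83\ka|x|^{1/2}\big\}\,,\qquad
u(\ell)\geq\tfrac12m(\pi/\ell)\,.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Step 1: a fixed point.} Let $X$ be the set of concave profiles that
are linear on $[0,\de]$ and satisfy $u(\ell)=1$. Its elements have Lipschitz
constant at most $1/\de$, so $X$ is a nonempty compact convex subset of
$C([0,\ell])$. Given $u\in X$, let $f_u$ be the continuous function that
equals $(\cL u/\cL u(\ell))^{1/2}$ on $[\de,\ell]$, is linear on $[0,\de]$
and vanishes at~$0$. By Lemma~\ref{L.G}, it is well defined and takes values
in $[0,1]$.

Let $\Psi(u)$ be the least concave majorant of $f_u$ on $[0,\ell]$. We use
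the standard properties of the least concave majorant of a continuous
function on a compact interval: it is continuous, it agrees with the
function at both endpoints, it is affine on each component of the set where
the two differ, and it depends continuously on the function in the uniform
norm. Thus $\Psi(u)$ vanishes at~$0$ and attains its maximum~$1$ at~$\ell$,
so it is nondecreasing. It is linear on $[0,\de]$, since replacing it there
by its chord gives another concave majorant of $f_u$. Hence $\Psi:X\to X$ is
continuous, and it has a fixed point $u_*$ by Schauder's theorem.

Set $u:=\cL u_*(\ell)\,u_*$ and $f:=\cL u_*(\ell)\,f_{u_*}$. Then $u$ is the
least concave majorant of $f$, and $f=\sqrt{\cL u}$ on $[\de,\ell]$.

\smallskip\noindent\emph{Step 2: the equation.} The function
$\rho:=\cL u/u^2$ is continuous on $(0,\ell]$, with $\rho\leq1$ on
$[\de,\ell]$ and $\rho(\ell)=1$. The measure $z$ is finite and supported in
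$[\de,\ell]$, where $A(x,a)=\frac83\ka x^{3/2}+O(x^2)$ uniformly as
$x\to0^+$. Since $u$ is linear near $0$, it follows that
$\rho(0^+)=+\infty$.

Suppose that $\rho(x_0)<1$ for some $x_0\in[\de,\ell)$, and let
$(x_1,x_2)$ be the component of $\{u>f\}$ that contains $x_0$. Then
$\rho(x_2)=1$. As $u-f$ is linear on $[0,\de]$ and vanishes at~$0$, either
$x_1=0$, or else $x_1\geq\de$ and $\rho(x_1)=1$. In both cases $\rho$
attains a minimum inside $(x_1,x_2)$, where $u$ is affine. This contradicts
Lemma~\ref{L.nomin}, so $\rho=1$ on $[\de,\ell]$. The same argument on
$(0,\de)$ now shows that $\rho\geq1$ there.

\smallskip\noindent\emph{Step 3: the bounds.} On $[0,\ell]$ we have
$u^2\leq\cL u\leq\frac83\ka\sqrt x\,u$ by Lemma~\ref{L.F}. Also,
$u(\ell)^2\leq Lu(\ell)\leq u(\ell)$. This proves the upper bound.

For the lower bound, let $\psi(x):=\sin(\pi x/\ell)$, which satisfies
$\int_0^\ell G(x,y)\psi(x)\,dx=m(\pi/\ell)\psi(y)$. Since $\psi$ is
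increasing and concave on $[0,\de]$,
\[
\int_0^\de(\cL u)'\psi\leq u(\de)^2\psi(\de)
\leq2u(\de)\,\frac{u(\de)}{\de}\int_0^\de\psi=2u(\de)\int_0^\de u'\psi\,.
\]
On $[\de,\ell]$ we have $(\cL u)'=2uu'$. Therefore, by Lemma~\ref{L.G},
\[
m(\pi/\ell)\int_0^\ell u'\psi=\int_0^\ell(\cL u)'\psi
\leq2u(\ell)\int_0^\ell u'\psi\,.\qedhere
\]
\end{proof}

We now let $\de\to0$. To reach the solitary wave we then let the period tend
to infinity, as is done in~\cite{ENW}.

\begin{prop}\label{P.exist}
For each $P\in(0,\infty]$ there is a concave profile $u_P$ that
solves~\eqref{reduced} and satisfies
\begin{equation}\label{holder}
|u_P(x+y)-u_P(x)|\leq u_P(y)\leq\min\big\{1,\tfrac83\ka|y|^{1/2}\big\}\,,
\qquad x,y\in\RR\,.
\end{equation}
The profile $u_\infty$ is the locally uniform limit of $u_{P_n}$ for a
sequence of finite periods $P_n\to\infty$.
\end{prop}

\begin{proof}
A concave profile is a nondecreasing subadditive function of the distance to
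the nearest crest, so it obeys the first inequality in~\eqref{holder}. Thus
the functions of Lemma~\ref{L.approx} satisfy~\eqref{holder}, and for fixed
$P<\infty$ a subsequence of them converges uniformly as $\de\to0$. The limit
$u_P$ is concave on $[0,\ell]$ and satisfies~\eqref{reduced},
\eqref{apriori} and~\eqref{holder}. It is nonzero by~\eqref{apriori}.

By~\eqref{holder}, $u_{P_n}$ converges locally uniformly along some sequence
$P_n\to\infty$. The limit $u_\infty$ is even, and it is concave and
nondecreasing on $[0,\infty)$. It satisfies~\eqref{holder}, and it
solves~\eqref{reduced} by dominated convergence. It remains to check that
$u_\infty\not\equiv0$. Integrating~\eqref{holder} against $K(y)$ gives
$u_P-Lu_P\leq Lu_P(0)$, so
\[
u_P-u_P^2=u_P-Lu_P+Lu_P(0)\leq2Lu_P(0)\,.
\]
For large $P$, the function $u_P$ takes the value $\frac14$
by~\eqref{apriori}. Hence $Lu_P(0)\geq\frac3{32}$, and this passes to the
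limit.
\end{proof}

\begin{prop}\label{P.strict}
The function $u_P$ is smooth on $(0,P)$, and $u_P''<0$ there.
\end{prop}

\begin{proof}
Write $u:=u_P$. It is positive on $(0,P)$, so it is smooth there by
Proposition~\ref{P.reduction} and fact~(A). If $P<\infty$, then $u$ is
symmetric about $\ell$, so $u'(\ell)=0$. Thus $z$ has no atoms, and it
suffices to consider $x\in(0,\ell]$.

Differentiating~\eqref{reduced} twice and using Lemma~\ref{L.F}, we see that
$-2uu''=Q$ almost everywhere in $(0,\ell)$. Take points $x_n\to x$ at which
this identity holds. By Lemma~\ref{L.ABD}, for large $n$ the functions
$D(x_n,\cdot)$ have the $z$-integrable lower bound
$-2k(x/2)\mathbf 1_{\{a>x/2\}}$. Fatou's lemma then gives
\[
-2u(x)u''(x)=\lim_{n\to\infty}Q(x_n)\geq Q(x)\,.
\]
If $x<\ell$, then $Q(x)>0$ by Proposition~\ref{P.key}. If $x=\ell<\infty$,
then $Q(\ell)=2\int k(\ell-a)\,dz(a)>0$.
\end{proof}

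\section{Uniqueness}\label{S.unique}

The existence of one strictly concave solution excludes all other monotone
ones, concave or not. Inequality~\eqref{ground} below is an instance of the
classical ground state inequality, or Schur test; see~\cite{FS} for its use
with nonlocal operators.

\begin{prop}\label{P.unique}
For each $P\in(0,\infty]$, the only profile that solves~\eqref{reduced}
is~$u_P$.
\end{prop}

\begin{proof}
Write $u:=u_P$, and let $\tilde u$ be any profile that
solves~\eqref{reduced}. By Lemma~\ref{L.G}, $\tilde u^2$ is absolutely
continuous and positive on $(0,\ell]$. As $\tilde u$ is also bounded,
continuous and monotone, it is absolutely continuous on $[0,\ell]$ with
$\tilde u'\in L^1(0,\ell)$. Almost everywhere,
\[
2u(x)u'(x)=\int_0^\ell G(x,y)u'(y)\,dy\,,\qquad
2\tilde u(x)\tilde u'(x)=\int_0^\ell G(x,y)\tilde u'(y)\,dy\,,
\]
and in particular $0<\tilde u'<\infty$. The symmetry of $G$ and Tonelli's
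theorem give
\begin{equation}\label{sym}
\int_0^\ell\tilde u\,\tilde u'u'=\int_0^\ell u\,u'\tilde u'\,.
\end{equation}
Next we integrate the inequality
\[
2u'(x)u'(y)\leq u'(x)^2\,\frac{\tilde u'(y)}{\tilde u'(x)}
+u'(y)^2\,\frac{\tilde u'(x)}{\tilde u'(y)}
\]
against $G(x,y)\,dx\,dy$ to obtain
\begin{equation}\label{ground}
\int_0^\ell u\,(u')^2\leq\int_0^\ell\tilde u\,(u')^2\,.
\end{equation}
By concavity and~\eqref{holder}, $uu'\leq u^2/x$ is bounded on $(0,\ell)$.
So both sides of~\eqref{sym} and the left side of~\eqref{ground} are finite.

Let $z$ be the measure associated with $u$. If $f$ is nondecreasing and
absolutely continuous with $f(0)=0$, then $\int f\,dz=\int_0^\ell f'u'$ by
Tonelli's theorem. Applying this to $\tilde u^2$, $u^2$ and $u\tilde u$, and
using~\eqref{sym} and~\eqref{ground}, we get
\[
\int(\tilde u^2+u^2)\,dz=2\int_0^\ell(\tilde u\tilde u'+uu')\,u'
\leq2\int_0^\ell(u\tilde u'+\tilde uu')\,u'=2\int u\tilde u\,dz\,.
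\]
The left side is finite, so $\int(\tilde u-u)^2\,dz=0$. Since $z$ has a
positive density by Proposition~\ref{P.strict}, we conclude that
$\tilde u=u$.
\end{proof}

\section{The linearized equation at the crest}\label{S.linear}

Fix $P\in(0,\infty]$ and let $u:=u_P$, regarded as a function on the whole
line. We write
\[
u(x)=\la\sqrt x\,\big(1+V(x)\big)\,,\qquad 0<x<\infty\,.
\]
The function $V$ is continuous. By~\eqref{holder}, it is bounded and tends
to $-1$ at infinity. By fact~(B), it tends to $0$ as $x\to0^+$.

For a function $g$ on $(0,\infty)$ we use the notation
\[
T_gf(x):=\int_0^\infty g(\tau)f(x\tau)\,\frac{d\tau}\tau\,,\quad
\hat g(p):=\int_0^\infty g(\tau)\tau^p\,\frac{d\tau}\tau\,,\quad
\|g\|_p:=\int_0^\infty|g(\tau)|\tau^p\,\frac{d\tau}\tau\,.
\]
If $|f(x)|\leq x^p$ on $(0,\infty)$, then $|T_gf(x)|\leq\|g\|_px^p$.

Splitting $K=\ka|\cdot|^{-1/2}+R$, we get
\[
\cL u(x)=\ka\sqrt x\int_0^\infty\Phi(\tau)u(x\tau)\,d\tau+\cR u(x)\,,
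\]
where
\begin{align*}
\Phi(\tau)&:=|1-\tau|^{-1/2}+(1+\tau)^{-1/2}-2\tau^{-1/2}\,,\\
\cR u(x)&:=\int_0^\infty\big(R(y-x)+R(y+x)-2R(y)\big)u(y)\,dy\,.
\end{align*}
Set $h(\tau):=\tau^{3/2}\Phi(\tau)/\pi$. Then $\|h\|_p<\infty$ for
$-1<p<1$, and $\hat h(0)=\frac12$ by Lemma~\ref{L.symbol}. Since
$\pi\ka=2\la$, dividing~\eqref{reduced} by $2\la^2x$ gives
\begin{equation}\label{Veq}
(I-T_h)V=S\,,\qquad S(x):=\frac{\cR u(x)}{2\la^2x}-\frac{V(x)^2}2\,.
\end{equation}
In particular, $S$ is bounded.

\begin{lemma}\label{L.R}
One has $\cR u\leq0$, and $\cR u(x)=2\la^2d\,x^2+O(x^4)$ for some constant
$d$.
\end{lemma}

\begin{proof}
The derivatives of $K$ decay exponentially by~\eqref{Knu}, so $R''$, $R'''$
and $R^{(4)}$ are integrable on $\RR$. Hence the kernel of $\cR$ is
integrable in $y$, and
\[
\cR u(x)=\int_0^x(x-t)\,(R''*u)(t)\,dt\,.
\]
As $R''*u$ is even and has two bounded derivatives, the expansion follows.

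Suppose now that $P<\infty$, and let $\xi_n:=n\pi/\ell$. By~\eqref{uz}, the
Fourier series of $u$ is
\[
u(x)=a_0-\sum_{n=1}^\infty a_n\cos(\xi_nx)\,,\qquad
a_n=\frac2{\ell\xi_n^2}\int\big(1-\cos(\xi_na)\big)\,dz(a)\geq0\quad(n\geq1)\,,
\]
and $\sum_{n\geq1} a_n\leq C\int a\,dz(a)<\infty$. The operator $\cR$
annihilates constants, and the Fourier transform of $R$ is
$m(\xi)-|\xi|^{-1/2}$. Therefore
\[
\cR u(x)=-\sum_{n=1}^\infty a_n\big(\xi_n^{-1/2}-m(\xi_n)\big)\big(1-\cos(\xi_nx)\big)\leq0\,.
\]
The case $P=\infty$ follows from Proposition~\ref{P.exist} and dominated
convergence.
\end{proof}

The inverse of $I-T_h$ is described in the next lemma, which is proved in
Appendix~\ref{S.appendix}.

\begin{lemma}\label{L.resolvent}
Equation~\eqref{p0} has exactly one solution $p_0$ in $(\frac12,\frac34)$.
There are a constant $C_0>0$ and a function $r_0$, with $\|r_0\|_p<\infty$
for $0\leq p<\frac32$, such that
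\[
r(\tau):=r_0(\tau)+C_0\tau^{-p_0}\mathbf 1_{\{\tau>1\}}
\]
satisfies $(I+T_r)(I-T_h)f=f$ for every bounded continuous $f$. Moreover,
\begin{equation}\label{cancel}
1+\hat r_0(1)=\frac{C_0}{1-p_0}\,.
\end{equation}
\end{lemma}

\begin{prop}\label{P.asymp}
There is $c>0$ such that $V(x)=-c\,x^{p_0}+O(x^{2p_0})$ as $x\to0^+$.
\end{prop}

\begin{proof}
By~\eqref{Veq} and Lemma~\ref{L.resolvent}, $V=S+T_rS$. We first show that
$V=O(\sqrt x)$. The constant $C_1:=1+\|r\|_0+\|r\|_{1/2}$ is finite because
$p_0>\frac12$. Since $V(0^+)=0$, $\cR u=O(x^2)$ and $S$ is bounded, there is
$C_2$ such that
\[
|S(x)|\leq\frac{|V(x)|}{2C_1}+C_2\sqrt x\qquad\text{for all }x>0\,.
\]
For $\epsilon>0$, the number
$\Lambda_\epsilon:=\sup_{x>0}|V(x)|/(\epsilon+\sqrt x)$ is finite, and the
equation gives $\Lambda_\epsilon\leq\frac12\Lambda_\epsilon+C_1C_2$. Letting
$\epsilon\to0$, we get $|V(x)|\leq2C_1C_2\sqrt x$. Consequently,
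$|S(x)|\leq C\min\{1,x\}$.

We can therefore define
\[
c:=-C_0\int_0^\infty S(y)\,y^{-1-p_0}\,dy\,.
\]
By Lemma~\ref{L.R}, $S\leq-V^2/2$. As $V\not\equiv0$, we have $c>0$. The
identity $V=S+T_rS$ now reads
\[
V(x)=-c\,x^{p_0}+\cT S(x)\,,\qquad
\cT f(x):=f(x)+T_{r_0}f(x)-C_0\int_0^1\tau^{-p_0}f(x\tau)\,\frac{d\tau}\tau\,.
\]
If $p_0<p<\frac32$ and $f=O(x^p)$ on $(0,\infty)$, then $\cT f=O(x^p)$.
Taking $p=1$ shows that $V=O(x^{p_0})$ near~$0$. Since $1<2p_0<\frac32$ and
$S$ is bounded, Lemma~\ref{L.R} then gives $S(x)-d\,x=O(x^{2p_0})$ on
$(0,\infty)$. By~\eqref{cancel}, $\cT$ annihilates the function $x$. Hence
$\cT S=O(x^{2p_0})$.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{mainthm}]
By Propositions~\ref{P.reduction}, \ref{P.exist} and~\ref{P.unique}, there
is exactly one highest wave of period $P$, namely $\vp=\frac\mu2-u_P$. It is
in $C^{1/2}(\RR)$ by~\eqref{holder}, and it is strictly decreasing on
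$[0,\ell)$ by Lemma~\ref{L.G} and~\eqref{reduced}.
Proposition~\ref{P.strict} shows that $\vp$ is smooth with $\vp''>0$ on
$(0,P)$. Finally, Proposition~\ref{P.asymp} gives~\eqref{asymp} with
$c_P=\la c>0$.
\end{proof}

\appendix
\section{The inverse of $I-T_h$}\label{S.appendix}

Here we compute $\hat h$, locate the zeros of $1-\hat h$, and prove
Lemma~\ref{L.resolvent}. Let $\mathrm B$ denote the beta function, and set
\[
\ga(p):=\frac2\pi\,\mathrm B\big(p+\tfrac32,\tfrac12\big)
=\frac2\pi\int_0^1\frac{y^{p+1/2}}{\sqrt{1-y}}\,dy\,,\qquad
\om(p):=\frac2{1+\tan\frac{\pi p}2}=1-\tan\big(\tfrac{\pi p}2-\tfrac\pi4\big)\,.
\]
Both functions are holomorphic in the strip $-\frac12<\re p<\frac32$, and
equation~\eqref{p0} says that $\om(p)=\ga(p)$.

\begin{lemma}\label{L.symbol}
For $-1<\re p<1$ one has $\hat h(p)=\ga(p)/\om(p)$. In particular,
$\hat h(0)=\frac12$.
\end{lemma}

\begin{proof}
The function
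\[
H(p):=\int_0^\infty\big(|1-\tau|^{-1/2}+(1+\tau)^{-1/2}
-2\tau^{-1/2}\mathbf 1_{\{\tau>1\}}\big)\tau^{p+1/2}\,d\tau
\]
is holomorphic for $-\frac32<\re p<1$, and $\pi\hat h(p)=H(p)-2/(p+1)$ when
$\re p>-1$. When $-\frac32<\re p<-1$, the three terms can be integrated
separately, which gives
\[
H(p)-\frac2{p+1}=\mathrm B\big(p+\tfrac32,\tfrac12\big)
+\mathrm B\big(-p-1,\tfrac12\big)+\mathrm B\big(p+\tfrac32,-p-1\big)\,.
\]
By the reflection formula, the right side equals
\[
\mathrm B\big(p+\tfrac32,\tfrac12\big)\Big(1-\cot\pi p+\frac1{\sin\pi p}\Big)
=\mathrm B\big(p+\tfrac32,\tfrac12\big)\big(1+\tan\tfrac{\pi p}2\big)\,.
\]
The formula follows by analytic continuation. Lastly, $\ga(0)=1$ and
$\om(0)=2$.
\end{proof}

\begin{lemma}\label{L.zeros}
For some $\epsilon\in(0,\frac12)$, the function $\om-\ga$ has exactly one
zero $p_0$ in the strip $-\epsilon\leq\re p<\frac32$. This zero lies in
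$(\frac12,\frac34)$, and $(\om-\ga)'(p_0)<0$.
\end{lemma}

\begin{proof}
For $p=\alpha+it$,
\begin{equation}\label{omega}
\om(p)=1+\frac{\cos\pi\alpha-i\sinh\pi t}{\sin\pi\alpha+\cosh\pi t}\,.
\end{equation}
If $0\leq\alpha<\frac12$, then $\re\om>1=\ga(0)\geq|\ga|$, so there are no
zeros.

Let $\frac12\leq\alpha<\frac32$. The integral defining $\ga$ and the bound
$y|\log y|\leq1-y$ give
\[
|\ga(p)|\leq\ga(\tfrac12)=\frac8{3\pi}\,,\qquad|\ga'(p)|\leq\frac4{3\pi}\,.
\]
As $\ga$ is real on the real axis, it follows that
$|\im\ga|\leq0.85\min\{1,|t|\}$. On the other hand, by~\eqref{omega} and the
concavity of $\tanh$ on $[0,\infty)$,
\[
|\im\om|\geq\tanh\tfrac{\pi|t|}2\geq\tanh(\tfrac\pi2)\min\{1,|t|\}\geq0.9\min\{1,|t|\}\,.
\]
So any zero is real. On $[\frac12,\frac32)$ we have
$(\om-\ga)'\leq-\frac\pi2+\frac4{3\pi}<0$, while
\[
\om(\tfrac12)=1>\ga(\tfrac12)\,,\qquad
\om(\tfrac34)=2-\sqrt2<\frac7{3\pi}\leq\ga(\tfrac34)\,.
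\]
This gives exactly one zero, and it lies in $(\frac12,\frac34)$.

Finally, as $t\to\pm\infty$ we have $\om\to1\mp i$ and, by Stirling's
formula, $\ga=O(|t|^{-1/2})$, uniformly for $-\frac12<\alpha<\frac32$. Since
there are no zeros on the imaginary axis, there are none in a thin strip to
its left.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L.resolvent}]
The first assertion is contained in Lemma~\ref{L.zeros}. We have
$h(\tau)=O(\tau)$ as $\tau\to0$ and
$h(\tau)=\frac3{4\pi}\tau^{-1}+O(\tau^{-3})$ as $\tau\to\infty$. Hence
\[
h_0(\tau):=h(\tau)-\frac3{4\pi}\,\frac\tau{1+\tau^2}
\]
satisfies $\|h_0\|_p<\infty$ for $-1<p<3$. By Lemma~\ref{L.symbol} and
analytic continuation,
\[
\hat h_0(p)=\frac{\ga(p)}{\om(p)}-\frac3{8\cos(\pi p/2)}\,.
\]
On the strip $-\epsilon\leq\re p<\frac32$, consider
\[
W(p):=\frac{\ga(p)}{\om(p)-\ga(p)}-\hat h_0(p)-\hat h_0(p)^2\,.
\]
By Lemma~\ref{L.zeros}, its only singularity is a simple pole at $p_0$, with
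residue $-C_0$, where $C_0:=\ga(p_0)/|(\om-\ga)'(p_0)|>0$. As
$|\im p|\to\infty$, the quotient $\ga/\om$ is $O(|\im p|^{-1/2})$ and
$\ga/\om-\hat h_0$ decays exponentially. Thus $W(p)=O(|\im p|^{-3/2})$
uniformly in the strip, and we may define
\[
r_1(\tau):=\frac1{2\pi i}\int_{\re p=0}W(p)\,\tau^{-p}\,dp\,.
\]
Moving the contour to the left gives $r_1(\tau)=O(\tau^\epsilon)$ for
$\tau\leq1$. Moving it to the right gives
$r_1(\tau)=C_0\tau^{-p_0}+O(\tau^{-\alpha})$ for $\tau\geq1$ and each
$\alpha\in(p_0,\frac32)$. In particular $\|r_1\|_0<\infty$, and
$\hat r_1=W$ on the imaginary axis by Fourier inversion.

Let $\star$ denote convolution on the group $(0,\infty)$ with the measure
$d\tau/\tau$, and put
\[
r:=h_0+h_0\star h_0+r_1\,,\qquad
r_0(\tau):=r(\tau)-C_0\tau^{-p_0}\mathbf 1_{\{\tau>1\}}\,.
\]
Then $\|r_0\|_p<\infty$ for $-\epsilon<p<\frac32$. On the imaginary axis we
have $1+\hat r=\om/(\om-\ga)=(1-\hat h)^{-1}$. Hence $r-h-r\star h=0$ almost
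everywhere, which means that $(I+T_r)(I-T_h)=I$. The same relation can be
written as
\[
1+\hat r_0(p)+\frac{C_0}{p_0-p}=\frac{\om(p)}{\om(p)-\ga(p)}\,,
\]
and it extends to $-\epsilon<\re p<\frac32$ by analytic continuation. Since
$\om(1)=0$ and $\ga(1)\neq0$, setting $p=1$ gives~\eqref{cancel}.
\end{proof}

\end{document}
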